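# Kahn's conjecture on the chromatic index of hypergraphs: counterexamples and a sharp dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kahn conjectured in 1996 that the fractional, ordinary and list chromatic indices of hypergraphs with edges of bounded size agree asymptotically. We disprove this for every edge size $k\ge3$. Both asymptotic equalities fail, and for large $k$ each fails by a factor of at least $(1-o(1))\ln k$. On the other hand, we prove the conjecture, with an explicit formula of Goldberg–Seymour type, whenever every triple of vertices lies in $o(\Delta)$ edges. It follows that the conjecture holds for $t$-simple $k$-uniform hypergraphs, where $t\le k$, if and only if $t\le2$.

## 1. Introduction

Hypergraphs are finite and may have repeated edges. A hypergraph is *$k$-bounded* if its edges have size at most $k$, and *$t$-simple* if any two distinct edges share at most $t$ vertices. We write $\Delta_j$ for the largest number of edges containing a common set of $j$ vertices, and $\Delta=\Delta_1$. The fractional, ordinary and list chromatic indices of a $k$-bounded hypergraph satisfy
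$$\Delta\le\chi'_f\le\chi'\le\chi'_\ell\le k\Delta .$$

**Conjecture (Kahn [10]).** For all $k$ and $\varepsilon>0$ there is $K$ such that every $k$-bounded hypergraph satisfies $\chi'_\ell\le\max\{(1+\varepsilon)\chi'_f,K\}$.

### Previous results

There are two main known cases.

* If $\Delta_2=o(\Delta)$, then all three parameters are $(1+o(1))\Delta$. This is due to Pippenger and Spencer [15] for $\chi'$ and to Kahn [10] for $\chi'_\ell$.
* For multigraphs ($k=2$), Kahn proved the conjecture for $\chi'$ in [11] and for $\chi'_\ell$ in [12].

The survey [14] describes even the version for $\chi'$ as wide open.

Recent work concerns worst-case bounds in terms of $\Delta$. Following progress by Frederickson, Hao and Kelly [6], Qiao, Lu and Song [16] proved the Alon–Kim conjecture: $t$-simple $k$-uniform hypergraphs satisfy $\chi'\le(t-1+1/t+o(1))\Delta$. The case $t=k$ was known to follow from Kahn's conjecture (see [6]). These bounds do not decide whether $\chi'$ is close to $\chi'_f$ for a given hypergraph.

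### New results

**Theorem 1.** For every $k\ge3$ there is $g_k>1$ such that there are $k$-uniform hypergraphs $H_1,H_2$ of arbitrarily large maximum degree with
$$\chi'(H_1)\ge g_k\,\chi'_f(H_1),\qquad \chi'_\ell(H_2)\ge g_k\,\chi'(H_2).$$
One can take $g_k\ge\ln k-3\ln\ln k-O(1)$. With $g_3$ in place of $g_k$, the hypergraphs can be taken to be $3$-simple.

For the positive result, define
$$\Gamma(H)=\max_{U\subseteq V(H),\ |U|\ge2}\ \frac{\sum_{e\in E(H)}\lfloor |e\cap U|/2\rfloor}{\lfloor |U|/2\rfloor}.$$
The edges of a matching contribute at most $\lfloor|U|/2\rfloor$ to the numerator, so $\Gamma\le\chi'_f$.

**Theorem 2.** For all $k$ and $\varepsilon>0$ there are $\delta>0$ and $\Delta_0$ such that every $k$-bounded hypergraph $H$ with $\Delta(H)\ge\Delta_0$ and $\Delta_3(H)\le\delta\Delta(H)$ satisfies
$$\chi'_\ell(H)\le(1+\varepsilon)\max\{\Delta(H),\Gamma(H)\}.$$

The hypothesis covers both known cases above. Since $\Gamma\le3\Delta/2$, the theorem also refines the case $t=2$ of [16] and extends it to lists.

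Adding private vertices to edges changes none of the three chromatic indices, so we obtain the following dichotomy.

**Corollary 3.** Let $1\le t\le k$. Kahn's conjecture holds for $t$-simple $k$-uniform hypergraphs if and only if $t\le2$. It holds for $k$-uniform hypergraphs without repeated edges if and only if $k\le3$.

### Method and credit

Both theorems grow out of the list sparsification of Boyadzhiyska, Lang, Lo and Molloy [2]. They give each class of edges at a vertex a random palette, with disjoint palettes for conflicting classes. An edge keeps the colours common to the palettes at its ends, and a weighted nibble finishes the colouring. This works because palettes at different ends are independent.

For Theorem 2 we draw the palettes from hard-core distributions, which Kahn used in [11, 12], and show that enough independence survives. Splitting edges along pairs of large codegree, weighting by inverse probabilities and discarding overloaded parts also appear in [16].

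For Theorem 1 we force the palettes to be dependent, so that the two palettes of an edge share only about one colour. A fractional colouring can exploit such small intersections, but an integral colouring leaves a constant proportion of them empty. The forcing device is a dictatorship test in the spirit of [3, 7]. The reduction to $k=3$ uses the classical ring gadget for three-dimensional matching [8].

Sections 2 and 3 prove Theorem 1. Sections 4–6 prove Theorem 2. Notation is local to each of these two parts.

## 2. A rigid system of palettes

Let $q\ge4$ be even, let $m\ge1$, and let $\Omega$ be a finite set of *points* with $|\Omega|\ge q^2$. Let $X$ be the set of all maps $x:\Omega\to\mathbb Z_q\times[m]$. The *palette* of $x$ is
$$S_x=x^{-1}(\{0\}\times[m]).$$
For uniform $x$, each point lies in $S_x$ independently with probability $1/q$. A point $\omega$ is *popular* for $A\subseteq X$ if $\omega\in S_x$ for more than $2|A|/3$ elements $x\in A$.

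A *random test* is a tuple $(x^1,\dots,x^q)$ chosen as follows. Label the points independently and uniformly with labels from $[q]$. Then, independently for each $i$, choose $x^i$ uniformly among the elements whose palette is the set of points labelled $i$. Each $x^i$ is uniform in $X$, and the $q$ palettes are disjoint.

**Lemma 4.** Let $Y=\sum_i a_i\epsilon_i$, where the $\epsilon_i$ are independent uniform signs, $|a_i|\le2/3$ and $\sum a_i^2\le4$. Then $\mathbb P(|Y|\le2/3)\ge c_1:=4^{-36}$.

*Proof.* Start with each term in its own group. While there are two groups of variance at most $1/9$, merge them. At most 36 groups remain. Each is a single term or has variance at most $2/9$.

By Chebyshev's inequality and independence, with probability at least $2^{-36}$ all group sums lie in $[-2/3,2/3]$. In that case, signs for the group sums can be chosen greedily so that their total also lies in this interval. Multiplying the group sums by fresh independent signs preserves the law of $Y$, and produces this choice with probability at least $2^{-36}$. ∎

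**Lemma 5.** There are absolute constants $c_2,C_0>0$ with the following property. Suppose that $A\subseteq X$ has no popular point and has density $\mu$, where $C_0/q^2\le\mu\le1/q$. Then, with probability at least $c_2(q\mu)^2$, at least two entries of a random test lie in $A$.

*Proof.* Put $p=1/q$ and $f(S)=\mathbb P(x\in A\mid S_x=S)$. Under the $p$-biased measure, $\mathbb Ef=\mu$ and $\mathbb Ef^2\le\mu$. Expand $f$ in the orthonormal basis
$$\phi_T(S)=\prod_{\omega\in T}\frac{\mathbf 1_{\omega\in S}-p}{\sqrt{p(1-p)}}\qquad(T\subseteq\Omega).$$

Let $h=q/2$, and let $B$ be the set of points with label at most $h$. Put $\epsilon_\omega=1$ for $\omega\in B$ and $\epsilon_\omega=-1$ otherwise. These are independent uniform signs. For $i\le h$,
$$g(B):=\frac{\mathbb P(x^i\in A\mid B)}{\mu}=\sum_T\frac{\hat f(T)}{\mu\,(q-1)^{|T|/2}}\prod_{\omega\in T}\epsilon_\omega .$$
For $i>h$ the corresponding quantity is $g(\Omega\setminus B)$. Write
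$$g(B)=1+Y+R,\qquad g(\Omega\setminus B)=1-Y+R',$$
where $Y=\sum a_\omega\epsilon_\omega$ and $R,R'$ consist of the terms with $|T|\ge2$. By Parseval's identity,
$$\mathbb ER^2=\mathbb ER'^2\le\frac1{\mu(q-1)^2}\le\frac2{C_0}.$$

If $p_\omega$ is the proportion of $x\in A$ with $\omega\in S_x$, then $a_\omega=(p_\omega-p)/(1-p)$. Thus $|a_\omega|\le2/3$. Take $C_0\ge288/c_1$. Since $g\ge0$, we have $|Y|\le1+|R|+|R'|$, and so $\sum a_\omega^2=\mathbb EY^2\le4$.

By Lemma 4 and Chebyshev's inequality, with probability at least $c_1/2$ we have $|Y|\le2/3$ and $|R|,|R'|\le1/6$. In that case
$$g(B)\ge1/6\quad\text{and}\quad g(\Omega\setminus B)\ge1/6.$$

Condition on such a set $B$. Let $Z$ count the indices $i\le h$ with $x^i\in A$, and put $\nu=\mu g(B)$. For a point of $B$, the indicators of having label 1 and of having label 2 have correlation $-1/(h-1)$. Let $\tilde f(T)$ be the coefficients of $f$ in the $1/h$-biased basis on subsets of $B$. Then
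$$\mathbb P(x^1,x^2\in A\mid B)=\sum_{T\subseteq B}\tilde f(T)^2\Big(\frac{-1}{h-1}\Big)^{|T|}\le\nu^2+\frac{\nu}{(h-1)^2}.$$
Hence $\mathbb E[Z\mid B]=h\nu$ and $\mathbb E[Z^2\mid B]\le2h\nu+(h\nu)^2$. Since $h\nu\ge q\mu/12$ and $q\mu\le1$, Cauchy–Schwarz gives
$$\mathbb P(Z\ge1\mid B)\ge\frac{h\nu}{2+h\nu}\ge\frac{q\mu}{25}.$$
The same bound holds for the indices $i>h$. The two halves of the test are independent given $B$, so $c_2=c_1/1250$ works. ∎

The sets in the next lemma have size independent of $m$ and $\Omega$. This is what will keep the edge size bounded.

**Lemma 6.** There is an absolute constant $C$ such that the following holds for all sufficiently large even $q$ and all $m,\Omega$ as above. Let $r=\lceil3q\ln q\rceil$. There are $X_0\subseteq X$ with $|X\setminus X_0|\le|X|/q$ and $r$-element sets $F_x$, for $x\in X_0$, such that:

**(R1)** If $x\ne y$ and $S_x\cap S_y\ne\emptyset$, then $F_x\cap F_y=\emptyset$.

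**(R2)** If $I\subseteq X_0$ and the sets $F_x$, $x\in I$, are pairwise disjoint, then some point lies in $S_x$ for all but at most $C|X|/q^2$ elements $x\in I$.

*Proof.* Enlarge $C_0$ to an integer that is at least $\max\{3,2/c_2\}$. Put $b=C_0|X|/q^2$, which is an integer, and put $C=2C_0$. Sample $\lceil|X|\ln q\rceil$ independent tests.

A subset of $X$ of size $2b$ has density $\mu=2C_0/q^2\le1/q$. There are at most $(\mathrm e/\mu)^{2b}\le q^{4b}$ such sets. If one of them has no popular point, the probability that no test has two entries in it is at most
$$\exp\big(-c_2(q\mu)^2|X|\ln q\big)\le q^{-8b}.$$
So, with probability at least $1-q^{-4b}$, every $2b$-set without a popular point contains two entries of some test.

An element with nonempty palette occurs in a binomial number of tests, with mean between $q\ln q$ and $q\ln q+1$. By Chebyshev's inequality, it occurs in at least $r$ tests with probability at most $1/(q\ln q)$. By Markov's inequality, with probability at least $1-2/\ln q$ at most $|X|/(2q)$ elements do so. Fix tests with both properties.

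Obtain $X_0$ by deleting these elements and the at most $\mathrm e^{-q}|X|$ elements with empty palette. Let $F_x$ consist of the tests in which $x$ occurs, padded with private elements to size $r$. Then (R1) holds.

Let $I$ be as in (R2). We may assume $|I|\ge2b$. Entries of a test that lie in $X_0$ are distinct, since their palettes are nonempty and disjoint. So no test has two entries in $I$, and every $2b$-subset of $I$ has a popular point. In particular, there are a point $\omega$ and a $b$-set $A_1\subseteq I$ all of whose palettes contain $\omega$.

Suppose there is also a $b$-set $A_2\subseteq I$ all of whose palettes avoid $\omega$. A popular point $\omega'$ of $A_1\cup A_2$ differs from $\omega$ and lies in the palettes of more than $b/3$ elements of $A_1$. But only $|X|/q^2\le b/3$ elements of $X$ have both $\omega$ and $\omega'$ in their palette. This contradiction proves (R2). ∎

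## 3. Proof of Theorem 1

### 3.1 The construction

Fix an integer $t\ge2$. Let $q$ be the least even integer that is large enough for Lemma 6 and satisfies
$$q\,\mathrm e^{-t-2}\ge2Ct(t+1)+5.\tag{1}$$
Then $r=O(t^3\mathrm e^t)$. Let $m\ge q$ tend to infinity, and put $D=qm$. We treat two cases in parallel.

* **Case I.** Call $x$ *balanced* if it takes each of its $D$ possible values at least $|\Omega|/(D+1)$ times. Take $\Omega$ so large that at most $|X|/m$ elements are unbalanced. Let $X_1$ be the set of balanced elements of $X_0$.
* **Case II.** Take $|\Omega|=D$ and $X_1=X_0$.

For $j\in[m]$, let $s_j$ be the permutation of $\mathbb Z_q\times[m]$ that fixes each $(a,j)$ and sends $(a,i)$ to $(a+q/2,i)$ for $i\ne j$. These commuting involutions act on $X$ by composition. The group they generate has orbits of size at most $2^m$. Put
$$S(x,j):=x^{-1}(0,j)=S_x\cap S_{s_jx}=S(s_jx,j).$$

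A *link* is a pair $e=(\{x,s_jx\},j)$ with $x,s_jx\in X_1$ and $S(x,j)\ne\emptyset$. Its *ends* are $x$ and $s_jx$, which may coincide, and its palette is $S_e=S(x,j)$. Let $H$ have one edge $F_x\cup F_{s_jx}$ for each link. We identify links with these edges. The hypergraph $H$ is $2r$-bounded.

For each point $\omega$, the links $e$ with $\omega\in S_e$ form a matching $M_\omega$. Indeed, two such links cannot share an end $x$, because $x(\omega)=(0,j)$ determines $j$. Distinct ends have disjoint sets $F_x$ by (R1).

In Case I, giving each $M_\omega$ weight $(D+1)/|\Omega|$ yields a fractional colouring. In Case II, the $D$ matchings cover all links. Therefore
$$\chi'_f(H)\le D+1\ \text{ in Case I},\qquad \chi'(H)\le D\ \text{ in Case II}.\tag{2}$$

### 3.2 The lower bound

**Lemma 7.** For large $m$ there are lists $L_x$ of size $tD$, for $x\in X$, that are constant on orbits and have the following property. If each link is given the list of its ends, then every proper partial colouring of $H$ from these lists leaves at least $m|X|/q$ links uncoloured. In Case I, all the lists are equal.

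*Proof.* We use a set $\mathcal C$ of $t(t+1)D$ colours. Given a map $\varphi:\mathcal C\to\Omega$, call a pair $(x,j)\in X\times[m]$ *starved* if $S(x,j)$ is nonempty and disjoint from $\varphi(L_x)$. We first choose the lists so that
$$\text{for every }\varphi,\text{ at least }(\mathrm e^{-t-2}-o(1))\,m|X|\text{ pairs are starved.}\tag{3}$$
For uniform $x$, the set $S(x,j)$ contains each point independently with probability $1/D$.

In Case I, take all lists equal. The proportion of starved pairs is at least $(1-1/D)^{tD}-1/m=\mathrm e^{-t}-o(1)$.

In Case II, give each orbit an independent uniform $tD$-subset of $\mathcal C$. Fix $\varphi$ and put $n_\omega=|\varphi^{-1}(\omega)|$. The average of the $n_\omega$ is $t(t+1)$. A random list avoids $n$ given colours with probability
$$\psi(n)=\binom{|\mathcal C|-n}{tD}\Big/\binom{|\mathcal C|}{tD},$$
which is a convex function of the integer $n\in[0,|\mathcal C|]$. For each $\omega$, the proportion of pairs with $S(x,j)=\{\omega\}$ is $D^{-1}(1-1/D)^{D-1}\ge1/(\mathrm eD)$. So the expected proportion of starved pairs is at least
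$$\frac1{\mathrm eD}\sum_\omega\psi(n_\omega)\ \ge\ \frac{\psi(t(t+1))}{\mathrm e}\ =\ \frac1{\mathrm e}\Big(\frac t{t+1}\Big)^{t(t+1)}-o(1)\ \ge\ \mathrm e^{-t-2}-o(1).$$

Different orbits contribute independently, and an orbit $O$ contributes at most $m|O|$ pairs. Recall that $|X|=D^D$. By Hoeffding's inequality, the number of starved pairs falls more than $|X|$ below its mean with probability at most
$$\exp\big(-2D^D/(m^22^m)\big).$$
There are only $D^{t(t+1)D}$ maps $\varphi$, so a union bound gives lists satisfying (3).

Now consider a proper partial colouring, and fix a colour $c$. The sets $F_x$, where $x$ ranges over the ends of links coloured $c$, are pairwise disjoint. For ends of different links this follows from properness. For distinct ends of one link it follows from (R1). Let $\varphi(c)$ be a point given by (R2).

A link $e$ of colour $c$ with $\varphi(c)\notin S_e$ has an end $x$ with $\varphi(c)\notin S_x$. Links of the same colour share no ends, so there are at most $C|X|/q^2$ such links. Summing over $c$, at most $Ct(t+1)m|X|/q$ coloured links arise from starved pairs.

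At most $(2/q+o(1))m|X|$ pairs $(x,j)$ have $x$ or $s_jx$ outside $X_1$, and each link arises from at most two pairs. By (3) and (1), the number of uncoloured links is at least
$$\frac{m|X|}{2q}\Big(q\,\mathrm e^{-t-2}-2-o(1)-2Ct(t+1)\Big)\ge\frac{m|X|}q.\qquad∎$$

Thus $\chi'(H)>tD$ in Case I and $\chi'_\ell(H)>tD$ in Case II. In particular, $\Delta(H)\to\infty$.

Given large $k$, take the largest $t$ with $2r\le k$, so that $t\ge\ln k-3\ln\ln k-O(1)$. Pad the edges to size $k$ with private vertices. By (2), Theorem 1 holds for this $k$ with $g_k=t-1/2$.

### 3.3 Edges of size three

Take $t=2$, so that $q$ and $r$ are absolute constants. Put $d_x=m$ in Case I and $d_x=|S_x|$ in Case II.

We build a 3-bounded hypergraph $H'$. For each $x\in X_1$, write $F_x=\{v_1,\dots,v_r\}$. Introduce a new vertex $z_x$ and new *inner* vertices $a_1,b_1,\dots,a_r,b_r$. The *gadget* of $x$ has the following edges:

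* the *on-edges* $\{a_i,b_i,v_i\}$ for $1\le i\le r$, each with multiplicity $d_x$;
* the *off-edges* $\{b_i,a_{i+1}\}$ for $1\le i<r$ and $\{b_r,a_1,z_x\}$, each with multiplicity $D-d_x$.

For each link with ends $x,y$, add the edge $\{z_x,z_y\}$. We again call this edge a link.

**Upper bounds.** For a point $\omega$, take the on-edges of each $x$ with $\omega\in S_x$, the off-edges of all other $x$, and the links $e$ with $\omega\in S_e$. Ignoring multiplicities, this is a matching, for the same reasons as $M_\omega$.

In Case I, give each of these matchings weight $(D+1)/|\Omega|$. Since all $x\in X_1$ are balanced, each edge receives total weight at least its multiplicity. In Case II, each edge lies in at least as many of the $D$ matchings as its multiplicity. Hence (2) holds for $H'$.

**Lower bounds.** Put $\gamma=1/(4rq^2)$. Choose $L'_x\subseteq L_x$ of size $\lfloor(1+\gamma)D\rfloor$, constant on orbits, and all equal in Case I. Give the list $L'_x$ to the edges of the gadget of $x$ and to the links at $z_x$. Suppose that $H'$ has a proper colouring from these lists.

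Call $c\in L'_x$ *dirty at $x$* if it is missing at some inner vertex of the gadget of $x$. Inner vertices have degree exactly $D$, so at most $2r\gamma D$ colours are dirty at $x$. Uncolour every link whose colour is dirty at one of its ends. The links at $z_x$ have distinct colours, so this uncolours at most
$$2r\gamma D|X|=\frac{m|X|}{2q}$$
links.

Suppose that a link at $z_x$ keeps its colour $c$. The gadget edges of colour $c$ then induce a perfect matching of the cycle $a_1b_1\dots a_rb_r$. This matching avoids $b_ra_1$, because the link occupies $z_x$. So it consists of on-edges, and these cover $F_x$.

It follows that distinct ends of the remaining links of colour $c$ have disjoint sets $F_x$. The remaining links therefore give a proper partial colouring of $H$, contradicting Lemma 7.

Thus $\chi'(H')>(1+\gamma)D$ in Case I and $\chi'_\ell(H')>(1+\gamma)D$ in Case II. Padding with private vertices gives $3$-simple $k$-uniform examples for every $k\ge3$, with ratio at least $g_3=1+\gamma/2$. This completes the proof of Theorem 1. ∎

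## 4. A weighted colouring lemma

We use the Local Lemma in the conditional form of Erdős and Spencer [5]. Suppose that each bad event has at most $d$ designated neighbours, and has probability at most $p$ conditional on avoiding any family of other, non-neighbouring bad events. If $\mathrm ep(d+1)\le1$, then all bad events can be avoided.

The next lemma is a variant of the nibble theorems in [1, 10]. We include a proof because we need a weighted codegree condition, with $\sigma$ independent of $A$.

**Lemma 8.** For all $k$ and $0<\varepsilon\le1$ there is $\sigma>0$ such that the following holds for every $A\ge1$ and all sufficiently large $D$. Let $J$ be $k$-bounded with $\Delta(J)\le D$. Let $0\le w(e,c)\le A/D$ be weights on pairs of an edge and a colour, with at most $AD$ colours of positive weight for each edge. Suppose that, for all edges $e$, colours $c$ and distinct vertices $u,v$,
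$$\text{(a) }\sum_{c'}w(e,c')\ge1+\varepsilon,\qquad\text{(b) }\sum_{f\ni v}w(f,c)\le1,\qquad\text{(c) }\sum_{f\ni u,v}w(f,c)\le\sigma.$$
Then $J$ has a proper colouring in which every edge receives a colour of positive weight.

*Proof.* Put $\tau=\varepsilon/(10k)$ and $\xi=\tau\varepsilon/8$.

**Claim.** Suppose that $\sigma$ is small in terms of $k,\varepsilon$, and that all sums in (a) are at least $\ell\ge1+\varepsilon$. Then there are a proper partial colouring by colours of positive weight, and weights $w'\le2w$ on the uncoloured edges, with the following properties. The weights $w'$ satisfy (b), each uncoloured edge has total weight at least $\mathrm e^\xi\ell$, and $w'(e,c)=0$ whenever $c$ is used on an edge meeting $e$.

We first deduce the lemma. Apply the claim $\lceil\xi^{-1}\ln(8k)\rceil$ times. Each application at most doubles $\sigma$ and $A$. Afterwards, every uncoloured edge has total weight at least $8k$.

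Let each such edge independently choose a colour with probability proportional to its weight. Consider the events that two given intersecting edges both choose a given colour. By (b), those involving a fixed edge have total probability at most $k/(8k)=1/8$. So the events sharing an edge with a given event have total probability at most $1/4$. The general Local Lemma, with each parameter equal to twice the probability of its event, completes the colouring.

*Proof of the claim.* For every colour $c$ and edge $e$, independently place a Poisson number of *$c$-marks* on $e$, with mean $\tau w(e,c)$. Add independent dummy Poisson marks on single vertices so that the $c$-marks covering each vertex have total mean exactly $\tau$.

A vertex set is *$c$-free* if no $c$-mark meets it. By (c), for $|U|\le3k$,
$$\mathrm e^{-\tau|U|}\le\mathbb P(U\text{ is }c\text{-free})\le(1+O(\sigma))\,\mathrm e^{-\tau|U|}.\tag{4}$$
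Here $O(\cdot)$ depends only on $k,\varepsilon$.

An edge $e$ *wins* $c$ if exactly one $c$-mark meets $e$, and that mark was placed on $e$. This has probability at least $\tau\mathrm e^{-k\tau}w(e,c)$. Each edge that wins some colour takes one such colour. This partial colouring is proper.

Define
$$w_1(e,c)=w(e,c)\,\mathrm e^{\tau|e|}\,\mathbf 1[e\text{ is }c\text{-free}],\qquad Y_{v,c}=\sum_{f\ni v}w_1(f,c).$$
Let $w_2(e,c)=w_1(e,c)$ if $Y_{v,c}\le\mathrm e^{\tau+\xi}$ for all $v\in e$, and let $w_2(e,c)=0$ otherwise.

*Weight of an edge.* Fix $v\in e$ and condition on $e$ being $c$-free. If $f\cap e=\{v\}$, then by (4) the conditional mean of $w_1(f,c)$ is $(\mathrm e^\tau+O(\sigma))w(f,c)$. If $e,f,g$ pairwise intersect exactly in $\{v\}$, the conditional mean of $w_1(f,c)w_1(g,c)$ is $(\mathrm e^{2\tau}+O(\sigma))w(f,c)w(g,c)$. By (b) and (c), all other edges and pairs of edges at $v$ contribute $O(\sigma)$ to the first two moments of $Y_{v,c}$.

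So $Y_{v,c}$ has conditional mean at most $\mathrm e^\tau+O(\sigma)$ and conditional variance $O(\sigma)$. For small $\sigma$, Chebyshev's inequality and (4) give $\mathbb Ew_2(e,c)\ge\mathrm e^{-\xi/2}w(e,c)$. Different colours are independent, so Hoeffding's inequality gives
$$\sum_cw_2(e,c)\ge\mathrm e^{-\xi}\ell\tag{5}$$
except with probability $\mathrm e^{-\beta D}$, for some $\beta=\beta(k,\varepsilon,A)>0$.

*Weight at a vertex.* Fix $v$ and $c$, and condition on all $c$-marks. For $f\ni v$, let $U_f$ indicate that $f$ wins no colour other than $c$. At most one edge at $v$ wins any given colour. Hence, for every set $\mathcal F$ of edges at $v$,
$$\mathbb E\prod_{f\in\mathcal F}U_f=\prod_{c'\ne c}\Big(1-\sum_{f\in\mathcal F}\mathbb P(f\text{ wins }c')\Big)\le\rho^{|\mathcal F|},\qquad\text{where }\rho=\mathrm e^{-\tau-4\xi}.$$
Here we used $\mathrm e^{-k\tau}(1+\varepsilon-A/D)\ge1+\varepsilon/2$.

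Write $\mathrm e^{sU_f}=1+(\mathrm e^s-1)U_f$ for $s\ge0$ and expand products. This shows that, at positive arguments, the moment generating function of $\sum_{f\ni v}w_2(f,c)U_f$ is at most that of the same sum with independent Bernoulli($\rho$) variables. The latter sum has mean at most $\rho\,\mathrm e^{\tau+\xi}=\mathrm e^{-3\xi}$. So Hoeffding's bound applies. After decreasing $\beta$ if necessary,
$$\sum_{f\ni v,\ f\text{ uncoloured}}w_2(f,c)\le\mathrm e^{-2\xi}\tag{6}$$
except with probability $\mathrm e^{-\beta D}$.

At most $AD^2$ colours are relevant at each vertex. Each instance of (5) or (6) depends only on marks within bounded distance in $J$. The dependency degree is therefore polynomial in $D$, and by the Local Lemma all instances can hold together. Take $w'=\mathrm e^{2\xi}w_2$. ∎

## 5. Hard-core matchings

Given positive *activities* $\lambda_e$ on the edges of a multigraph, the *hard-core distribution* chooses a matching $M$ with probability proportional to $\prod_{e\in M}\lambda_e$. We use two published results.

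**Theorem A (Edmonds [4]).** Every multigraph satisfies $\chi'_f=\max\{\Delta,\Gamma\}$.

**Theorem B (Kahn and Kayll [13]; see also [9, Section 2]).** For every $\varepsilon>0$ there is $K$ with the following property. If $D$ is a positive integer and a multigraph has $\chi'_f\le D$, then it has a hard-core distribution in which every edge has probability $1/((1+\varepsilon)D)$ and the activities at each vertex sum to at most $K$.

Theorem B is usually stated with $\chi'_f=D$. Adding a disjoint star with $D$ edges gives the form above. Parallel edges may be merged by adding their activities.

Let $G$ be a graph whose symmetric activity matrix $\Lambda=(\lambda_{uv})$ has row sums at most $K$. For disjoint vertex sets $U,W$, let $z_W(U)$ be the probability that the hard-core matching of $G-W$ covers no vertex of $U$. This is the ratio of the partition functions of $G-W-U$ and $G-W$. Write $z=z_\emptyset$. For pairwise disjoint $U,U',W$ and $v\notin W$, we have the standard identities
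$$z_W(U\cup U')=z_W(U)\,z_{W\cup U}(U'),\qquad\frac1{z_W(v)}=1+\sum_{u\notin W\cup\{v\}}\lambda_{vu}\,z_{W\cup\{v\}}(u).\tag{7}$$
In particular, $(1+K)^{-|U|}\le z_W(U)\le1$.

We need a form of correlation decay that also controls nearby vertices.

**Lemma 9.** Let $R\ge0$ be an integer, $I=\Lambda+\Lambda^2+\dots+\Lambda^R$ and $\theta=K/(K+1)$. If $U$ is disjoint from $W\cup W'$, then
$$|\ln z_W(U)-\ln z_{W'}(U)|\le\sum_{u\in U}\ \sum_{w\in W\triangle W'}I_{uw}+|U|\,\theta^RK.$$

*Proof.* By the first identity in (7), it suffices to treat $U=\{v\}$. We use induction on $R$. For $R=0$, the left side is at most $\ln(1+K)\le K$.

For $R\ge1$, apply the second identity to $W$ and to $W'$. Deleting the terms with $u\in W\triangle W'$ changes the two logarithms by at most $\sum_{u\in W\triangle W'}\lambda_{vu}$ in total. What remains are two values of the function
$$y\mapsto\ln\Big(1+\sum_{u\notin W\cup W'\cup\{v\}}\lambda_{vu}\mathrm e^{y_u}\Big)\qquad(y\le0).$$
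Its partial derivatives lie in $[0,\lambda_{vu}]$ and sum to at most $\theta$. By the mean value theorem, the two values differ by at most
$$\sum_u\alpha_u\,\big|\ln z_{W\cup\{v\}}(u)-\ln z_{W'\cup\{v\}}(u)\big|,$$
where $0\le\alpha_u\le\lambda_{vu}$ and $\sum\alpha_u\le\theta$. Apply the induction hypothesis, using $\alpha_u\le\lambda_{vu}$ for its first term and $\sum\alpha_u\le\theta$ for its second. ∎

## 6. Proof of Theorem 2

Assume $\varepsilon\le1$. Put $D=\lceil\max\{\Delta,\Gamma\}\rceil$ and $N=(1+\varepsilon)D$. Since $\varepsilon$ is arbitrary, it suffices to colour $H$ from any lists $L(e)$ of size $\lceil(1+\varepsilon)^5D\rceil$.

Take $\sigma$ from Lemma 8 and $K$ from Theorem B. Then choose, in this order, a small $\zeta>0$, an integer $R$ with $\theta^RK\le\zeta$, a small $\eta>0$, a small $\delta>0$ and a large $\Delta_0$. Constants in $O(\cdot)$ depend only on $k$ and $\varepsilon$.

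### Step 1: pieces

Call a pair of vertices *heavy* if it lies in at least $\eta D$ edges. The graph $G$ of heavy pairs on $V(H)$ has maximum degree at most $k/\eta$.

Partition each edge $e$ into *pieces* as follows. Each two-vertex component of $G[e]$ is a piece, and every other vertex of $e$ is a singleton piece. Let $E_p$ be the set of edges having $p$ as a piece, and let $d(p)=|E_p|$.

If an edge contains a heavy pair $uv$ but not as a piece, then it contains a further $G$-neighbour of $u$ or $v$. There are at most $(2k/\eta)\delta D\le\eta D/2$ such edges. In particular, $d(uv)\ge\eta D/2$.

Give each edge $uv$ of $G$ multiplicity $d(uv)$. The resulting multigraph has maximum degree at most $D$, and each set $U$ spans at most $\sum_e\lfloor|e\cap U|/2\rfloor$ of its edges. By Theorems A and B, $G$ has a hard-core matching $M$ with $\mathbb P(uv\in M)=d(uv)/N$ and with activity sums at most $K$.

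Regard $M$ as a partition of $V(H)$ into matched pairs and unmatched singletons. Let $\pi(p)$ be the probability that $p$ is a part, and put $n_p=N\pi(p)$. With the convention $\lambda_p=1$ for singletons, we have $\pi(p)=\lambda_pz(p)$.

For a pair piece, $n_p=d(p)$. For a singleton piece $p=\{u\}$,
$$n_p=N-\sum_vd(uv)\ge d(p)+\varepsilon D.$$
Consequently every piece $p$ satisfies
$$d(p)\le n_p,\qquad n_p\ge\eta D/2,\qquad|\{f\in E_p:v\in f\}|\le(\eta/\varepsilon)\,n_p\ \text{ for all }v\notin p.\tag{8}$$
For the last inequality, the count is at most $\delta D$ when $p$ is a pair. When $p=\{u\}$, it is at most $\eta D$ whether or not $uv$ is heavy.

### Step 2: weights

Let $\mathcal A_e$ be the event that all pieces of $e$ are parts of $M$. Its probability is $z(e)\prod_p\lambda_p$, where $p$ runs over the pieces of $e$. Since $\lambda_p\ge\pi(p)\ge\eta/4$, this probability is at least $1/B$, where $B=(4(1+K)/\eta)^k$. Define
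$$X_e=\frac{\mathbf 1[\mathcal A_e]}{\mathbb P(\mathcal A_e)},\qquad Y_p=\frac1N\sum_{f\in E_p}X_f,\qquad Y_{pp'}=\frac1N\sum_{f\in E_p\cap E_{p'}}X_f.$$

Call $e$ *good* if $Y_p\le1+\varepsilon$ for every piece $p$ of $e$, and $Y_{pp'}\le\sigma$ for all distinct pieces $p,p'$ of $e$. Set
$$w_M(e)=\frac{X_e\,\mathbf 1[e\text{ is good}]}{(1+\varepsilon)N}.$$
For every outcome $M$ and all distinct pieces $p,p'$,
$$w_M(e)\le B/D,\qquad\sum_{e\in E_p}w_M(e)\le1,\qquad\sum_{e\in E_p\cap E_{p'}}w_M(e)\le\sigma.\tag{9}$$

Let $Q_e$ be the union of the edges of $H$ that meet $e$. Then $w_M(e)$ is determined by the edges of $M$ that meet $Q_e$. Let $V_e$ be the set of vertices within $G$-distance $R+1$ of $Q_e$. Let $M^e$ be the set of edges of $M$ not contained in $V_e$.

### Step 3: the expected weight

We show that, for every edge $e$ and every possible value of $M^e$,
$$\mathbb E[w_M(e)\mid M^e]\ge\frac1{(1+\varepsilon)^3D}.\tag{10}$$

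Write $\mathbb P^*$ and $\mathbb E^*$ for probability and expectation given $M^e$. The rest of $M$ is then hard-core on $G-W$, where $W$ consists of the vertices outside $V_e$ and those covered by $M^e$. Every vertex of $W$ has distance more than $R$ from $Q_e$. Lemma 9 therefore gives $z_W(U)=(1+O(\zeta))z(U)$ for $U\subseteq Q_e$ with $|U|\le3k$. So, for all edges $f,g$ meeting $e$, not necessarily distinct from each other or from $e$,
$$\mathbb P^*(\mathcal A_e\cap\mathcal A_f\cap\mathcal A_g)=(1+O(\zeta))\,\mathbb P(\mathcal A_e\cap\mathcal A_f\cap\mathcal A_g).\tag{11}$$

Call vertices $u,v$ *close* if $u=v$ or $I_{uv}>\zeta$. Each vertex is close to at most $1+(K+\dots+K^R)/\zeta$ vertices. This bound does not depend on $\eta$.

Fix a piece $p$ of $e$. Call $f,g\in E_p$ *separated* if no vertex of $f\setminus p$ is close to a vertex of $g\setminus p$. Call them *tied* if they share a pair piece other than $p$. By (8) and the choice of $\eta$ and $\delta$, for each fixed $f\in E_p$:

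* at most $\zeta n_p$ edges of $E_p$ are not separated from $f$;
* at most $k\delta D\le\zeta n_p/B^2$ edges of $E_p$ are tied to $f$.

For $f,g\in E_p$, put
$$a_f=\pi(p)\,\mathbb E^*[X_f\mid\mathcal A_e],\qquad a_{fg}=\pi(p)^2\,\mathbb E^*[X_fX_g\mid\mathcal A_e].$$
We have three estimates.

1. In all cases, $a_{fg}\le B^2$.

2. Suppose that no two of $e,f,g$ are tied. If $\mathcal A_e,\mathcal A_f,\mathcal A_g$ are incompatible, then $a_{fg}=0$. Otherwise the activities cancel, and (11) gives
$$a_{fg}=(1+O(\zeta))\,\frac{z(p)^2\,z(e\cup f\cup g)}{z(e)\,z(f)\,z(g)}=O(1).$$

3. Suppose that $e,f,g$ are pairwise separated. Then they are disjoint outside $p$, so the three events are compatible. By (7) and Lemma 9, the fraction in the previous case equals
$$\frac{z_e(f\setminus p)}{z_p(f\setminus p)}\cdot\frac{z_{e\cup f}(g\setminus p)}{z_p(g\setminus p)}=1+O(\zeta).$$
Hence $a_{fg}=1+O(\zeta)$.

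In the same way, $a_f\le B$ always, $a_f=O(1)$ if $e,f$ are not tied, and $a_f=1+O(\zeta)$ if they are separated. Summing, and using $d(p)\le n_p$, we obtain
$$\mathbb E^*[Y_p\mid\mathcal A_e]=\frac1{n_p}\sum_fa_f=\frac{d(p)}{n_p}+O(\zeta),$$
$$\mathbb E^*[Y_p^2\mid\mathcal A_e]=\frac1{n_p^2}\sum_{f,g}a_{fg}=\Big(\frac{d(p)}{n_p}\Big)^2+O(\zeta).$$
By Chebyshev's inequality, $\mathbb P^*(Y_p>1+\varepsilon\mid\mathcal A_e)=O(\zeta)$.

If $p'$ is another piece of $e$, then no edge of $E_p\cap E_{p'}$ is separated from $e$. The same estimates give $\mathbb E^*[Y_{pp'}\mid\mathcal A_e]=O(\zeta)$. Since $\sigma$ depends only on $k,\varepsilon$, Markov's inequality gives $\mathbb P^*(Y_{pp'}>\sigma\mid\mathcal A_e)=O(\zeta)$.

Thus $\mathbb P^*(e\text{ is good}\mid\mathcal A_e)=1-O(\zeta)$. Also $\mathbb E^*X_e=1+O(\zeta)$ by (11). For small $\zeta$, this proves (10).

### Step 4: palettes and the colouring

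For each colour $c$, take an independent copy $M_c$ of $M$. The *palette* of a piece is the set of colours $c$ for which it is a part of $M_c$. Distinct intersecting pieces have disjoint palettes.

Put $w(e,c)=w_{M_c}(e)$ for $c\in L(e)$, and $w(e,c)=0$ otherwise. A colour of positive weight for $e$ lies in the palette of every piece of $e$.

Let $\mathcal B_e$ be the event that $\sum_cw(e,c)<1+\varepsilon$. Condition on $M_c^e$ for all $c$. The summands remain independent and lie in $[0,B/D]$. By (10), their sum has mean at least $(1+\varepsilon)^2$. By Hoeffding's inequality, the conditional probability of $\mathcal B_e$ is exponentially small in $D$.

This conditioning determines every event $\mathcal B_f$ with $Q_f\cap V_e=\emptyset$. We have $|V_e|\le k^2D(1+k/\eta)^{R+1}$, and each vertex lies in $Q_f$ for at most $kD^2$ edges $f$. So, for large $D$, at most $D^4$ events are not determined. By the conditional Local Lemma, we can choose the $M_c$ so that no $\mathcal B_e$ occurs.

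Let $J$ be the hypergraph whose vertices are the pieces and which has, for each $e\in E(H)$, an edge consisting of the pieces of $e$. It is $k$-bounded and has $\Delta(J)\le D$. By (9), Lemma 8 applies with $A=\max\{B,33\}$. It gives a proper colouring of $J$ by colours of positive weight, and hence a colouring of $H$ from the lists $L$.

Suppose that two edges of $H$ share a vertex $v$ and both receive colour $c$. In each of them, the piece containing $v$ is the part of $M_c$ containing $v$. So the two edges meet in $J$, a contradiction. The colouring of $H$ is therefore proper. ∎

## 7. A remaining question

For $k$-bounded hypergraphs of large maximum degree, Theorem 1 shows that the largest asymptotic values of $\chi'/\chi'_f$ and $\chi'_\ell/\chi'$ are at least $(1-o(1))\ln k$. Both are at most $k$. We have not determined their order of growth.
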